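\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remark}{Remark}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\calP}{\mathcal P}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title[Class field towers of almost all cyclic fields]{Class field towers of almost all cyclic fields: cohomological dimension and rank gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime. We prove that for almost all cyclic fields of degree $p$ over $\Q$ (imaginary, if $p=2$) the Galois group of the $p$-class field tower has cohomological dimension $2$ (dimension $3$, if $p=2$) and rank gradient zero. In particular, the $p$-ranks of the class groups in the tower grow sublinearly in the degree. This confirms a conjecture of Ershov for these fields.
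\end{abstract}
\maketitle

\section{Introduction}

\subsection{Class field towers}
Fix a prime $p$. Given a number field $K$, put $K_0=K$ and let $K_{m+1}$ be the Hilbert $p$-class field of $K_m$. The union $K_\infty$ of this tower is the maximal unramified pro-$p$ extension of $K$, and we write $G_K=\Gal(K_\infty/K)$. In 1964 Golod and Shafarevich \cite{GS} proved that $G_K$ can be infinite. By genus theory, their criterion applies to every cyclic field of degree $p$ with sufficiently many ramified primes.

The criterion says that $G_K$ is large, but it says little else about this group. We consider two basic questions. The first is whether an infinite $G_K$ has finite cohomological dimension, or even whether it is torsion-free. The second concerns the growth of class groups in the tower. Write $d(U)$ and $r(U)$ for the minimal numbers of generators and relators of a pro-$p$ group $U$. If $U$ is the open subgroup of $G_K$ fixing a field $E$, then $d(U)$ is the $p$-rank $\rk_p\Cl(E)$.

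\begin{Definition}
The \emph{rank gradient} of a finitely generated pro-$p$ group $G$ is the infimum of $(d(U)-1)/[G:U]$ over all open subgroups $U$.
\end{Definition}

Lower bounds for $d(U)$ come from the theory of Golod-Shafarevich groups. In Appendix~B to Ershov's paper \cite{Er1}, Jaikin-Zapirain showed that such a group $G$ has open subgroups $U$ of arbitrarily large index with $\log d(U)\geq(\log[G:U])^{\beta}$, for some $\beta>0$. The Schreier formula gives a linear upper bound. Hajir \cite{Ha} showed that linear growth does occur along suitably chosen unramified $p$-extensions. For the whole tower, Ershov conjectured that the rank gradient is zero, and remarked that the answer was not known in any example \cite[Problem~10]{Er2}.

As for the first question, Labute \cite{La} and Schmidt \cite{Sc} proved that the analogous Galois groups have cohomological dimension $2$ when ramification is allowed at a suitable finite set of primes. In the unramified case, the closest work known to us is the recent preprint of Vogel \cite{Vo}. It exhibits $12451$ $p$-class tower groups of imaginary quadratic fields which are mild, and hence of cohomological dimension $2$. We know of no earlier result for an infinite family of infinite towers, and of no infinite tower whose rank gradient has been determined.

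\subsection{The main theorem}
Let $\mathcal F$ be the set of cyclic fields of degree $p$ over $\Q$, required to be imaginary if $p=2$. We order $\mathcal F$ by the absolute value of the discriminant. Put
\begin{equation}\label{eq:chi}
s=\frac{t-t^p}{1-t^p},\qquad
\chi_d(t)=\begin{cases}1-d(1-t)s&\text{if $p$ is odd},\\ 1-d(1-t)s-t^2s&\text{if }p=2.\end{cases}
\end{equation}

\begin{Theorem}\label{main}
The following hold for all $K$ in a subset of $\mathcal F$ of density one. Here $d$ is the number of primes ramified in $K$.
\begin{itemize}
\item[(a)] The group $G_K$ has cohomological dimension $2$ if $p$ is odd, and $3$ if $p=2$.
\item[(b)] The group $G_K$ has rank gradient zero. More precisely,
$$\rk_p\Cl(K_m)\leq 1+\frac{d}{2^m}\,[K_m:\Q]\quad\text{for all }m\geq1.$$
\item[(c)] If $U$ is an open subgroup of $G_K$ with fixed field $E$, then
$$r(U)-d(U)=\dim_{\Fp}\mathcal O_E^\times/(\mathcal O_E^\times)^p.$$
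\item[(d)] If $\omega$ is the augmentation ideal of $\Fp[[\Gal(K_\infty/\Q)]]$, then
$$\sum_{n\geq0}\dim(\omega^n/\omega^{n+1})\,t^n=1/\chi_d(t).$$
\end{itemize}
\end{Theorem}

Shafarevich \cite{Sh} proved the inequality $\leq$ in (c) for every number field. Thus (c) says that his bound is attained at every level of the tower. Parts (a) and (b) and the Schreier formula give the following.

\begin{Corollary}
For almost all $K\in\mathcal F$ the group $G_K$ is infinite and torsion-free. Moreover, $\rk_p\Cl(E_m)=o([E_m:\Q])$ for every increasing sequence of finite extensions $E_m$ of $K$ with union $K_\infty$.
\end{Corollary}

We do not prove Ershov's conjecture for every number field, and we do not treat real quadratic fields. However, the fields that we do treat are described by an explicit condition on power residue symbols, which we now state.

Let $\calP$ consist of $p$ and the primes congruent to $1$ mod $p$. For $q\in\calP$ let $k_q$ be the cyclic field of degree $p$ in which $q$ is the only ramified finite prime. It is unique unless $q=p=2$. In that case there are three choices, and we fix one. For distinct $q,r\in\calP$ we draw an arrow $q\to r$ if $q$ does not split in $k_r$. For $r\neq p$ this means that $q$ is not a $p$-th power mod $r$.

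\begin{Definition}
(a) A \emph{core} is a subset $I\sqcup J$ of $\calP\setminus\{p\}$ of the following form.
\begin{itemize}
\item If $p$ is odd, then $I=\{a_1,\dots,a_4\}$ and $J=\{b_1,\dots,b_4\}$. We have $a_i\to b_j$ if $j-i\equiv0,1\pmod 4$, and $b_j\to a_i$ if $j-i\equiv 2,3\pmod4$. There are no other arrows.
\item If $p=2$, then $I=\{a_1,a_2,a_3\}$ and $J=\{b_1,\dots,b_4\}$. The primes $a_1,b_1,b_2$ are $3$ mod $4$, and the others are $1$ mod $4$. We have $a_i\to b_j$ for all $i,j$, and $b_j\to a_i$ unless $i=1$ and $j\leq2$. The only other arrow is $b_1\to b_2$.
\end{itemize}
(b) A finite set $S\subset\calP$ is \emph{well linked} if it can be ordered so that it begins with a core, and each later prime has arrows to at least two earlier primes that are congruent to $1$ mod $2p$.
\end{Definition}

Theorem~\ref{main} is the combination of the next two results.

\begin{Theorem}\label{crit}
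If the set of primes ramified in $K\in\mathcal F$ is well linked, then $K$ satisfies assertions (a)--(d) of Theorem~\ref{main}.
\end{Theorem}

\begin{Theorem}\label{dens}
The set of ramified primes is well linked for all $K$ in a subset of $\mathcal F$ of density one.
\end{Theorem}

For example, for $p=2$ the primes $(3,13,61;\,31,7,281,1061)$ form a core. Hence Theorem~\ref{crit} applies to $\Q(\sqrt{-3\cdot7\cdot13\cdot31\cdot61\cdot281\cdot1061})$.

\subsection{Outline of the proof}
We work with $\Gamma=\Gal(K_\infty/\Q)$, which contains $G_K$ with index $p$. It has a presentation with one generator $x_q$ and two relators $x_q^p$, $[x_q,y_q]$ for each ramified prime $q$. The initial forms of the relators define a graded algebra $A$, which surjects onto $\gr\Fp[[\Gamma]]$. It is natural to try to show, as in \cite{La}, that $\Gamma$ is mild. This cannot work, because $\Gamma$ has torsion. Instead we proceed in three steps.

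\begin{itemize}
\item[(1)] We prove a Golod-Shafarevich inequality which accounts for the identities among relators forced by the torsion. It implies that if the Hilbert series of $A$ is at most $1/\chi_d$, then $A=\gr\Fp[[\Gamma]]$ and the trivial module has a short explicit resolution.
\item[(2)] We prove this upper bound for a core, and show that it persists when primes are adjoined one at a time. This gives (a), (c) and (d).
\item[(3)] The algebra of a core has a $4$-dimensional module with trivial first cohomology. This module is not nilpotent and does not come from $\Gamma$. Nevertheless, once $\gr\Fp[[\Gamma]]$ is known, it can be used to bound the ranks of all terms of the Zassenhaus filtration. This gives (b).
\end{itemize}

The dimension count in Step~(1) follows the pattern of Vinberg's proof \cite{Vi} of the Golod-Shafarevich inequality. The use of leading terms in Step~(2) goes back to Anick \cite{An}, and the use of diagrams of primes to Labute \cite{La}. Lemma~\ref{mono} in Step~(3) is a Hopf algebra version of the known monotonicity of normalized mod $p$ Betti numbers in $p$-covers (see \cite{BLLS}).

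\subsection{Organization of the paper}
Steps (1) and (2) are carried out in Sections~2 and~3. Section~4 contains Step~(3) and completes the proof of Theorem~\ref{crit}. Theorem~\ref{dens} is proved in Appendix~A, which is independent of Sections 2--4.

\section{Presentations and a Golod-Shafarevich inequality with torsion}

We write $H_V$ for the Hilbert series of a graded space $V$. Inequalities between power series are coefficientwise. Modules are left modules unless stated otherwise.

\subsection{The groups $\Gamma_S$}
Let $S\subset\calP$ be finite, and let $k_S$ be the compositum of the fields $k_q$ with $q\in S$. Let $\Omega_S$ be the maximal pro-$p$ extension of $k_S$ unramified at all finite primes, and put $\Gamma_S=\Gal(\Omega_S/\Q)$.

Suppose that $S$ is the set of primes ramified in $K\in\mathcal F$. Then $K\subseteq k_S$ (for the appropriate choice of $k_2$), and $k_S/K$ is unramified. Hence $K_\infty=\Omega_S$, and $G_K$ has index $p$ in $\Gamma_S$.

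\begin{Proposition}\label{pres}
The group $\Gamma_S$ has a pro-$p$ presentation
$$\Gamma_S=\langle x_q\ (q\in S)\mid x_q^p,\ [x_q,y_q]\ (q\in S)\rangle,$$
in which $x_q$ generates an inertia group at $q$, of order $p$. Modulo the Frattini subgroup we have $y_q\equiv\prod_r x_r^{\ell_{qr}}$, where $\ell_{qq}=0$, and $\ell_{qr}\in\Fp$ is nonzero if and only if $q\to r$.

If $p=2$, a complex conjugation $c$ is congruent to $\prod_q x_q^{\varepsilon_q}$, where $\varepsilon_q=1$ if $k_q$ is imaginary and $\varepsilon_q=0$ otherwise.
\end{Proposition}

\begin{proof}
Let $\mathcal G_q$ be the maximal pro-$p$ quotient of the absolute Galois group of $\Q_q$. It maps onto the Galois group $\Z/p\times\Z_p$ of the compositum of $k_q\Q_q$ with the unramified $\Z_p$-extension of $\Q_q$. Let $N_q$ be the kernel.

The group $\mathcal G_q$ is minimally generated by an inertia element $x_q$, a Frobenius lift $y_q$ and, if $q=p=2$, a further inertia element $z$, which we choose in $N_q$. Then $\mathcal G_q/N_q$ is defined by the relators $x_q^p$, $[x_q,y_q]$ and, if present, $z$. In particular these relators imply the defining relations of $\mathcal G_q$.

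Let $\mathcal G$ be the Galois group of the maximal pro-$p$ extension of $\Q$ unramified outside $S\cup\{\infty\}$. We use Koch's description of this group \cite[\S\S11.1--11.4]{Ko}: it is minimally generated by the $x_q$ (and $z$, if present), and it is defined by the relations of the groups $\mathcal G_q$, $q\in S$. For $p=2$ the relation at $\infty$ is redundant by the product formula.

Now $\Gamma_S$ is the quotient of $\mathcal G$ by the normal closure of the images of the $N_q$, which gives the presentation. Its Frattini quotient is $\Gal(k_S/\Q)$, and $x_q$ acts nontrivially on $k_r$ only for $r=q$. The remaining assertions follow after multiplying $y_q$ by a power of $x_q$.
\end{proof}

We fix the image of $x_q$ in $\Gal(k_q/\Q)$ once and for all, so that $\ell_{qr}$ does not depend on $S$.

\subsection{The algebras $A_S$}
Let $L_S$ be the graded restricted Lie algebra over $\Fp$ with generators $\xi_q$ $(q\in S)$ of degree $1$ and relators
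$$\xi_q^p,\qquad[\xi_q,\eta_q],\qquad\text{where }\ \eta_q=\sum_{r\in S}\ell_{qr}\xi_r.$$
Its restricted enveloping algebra $A_S=u(L_S)$ is the associative algebra with the same presentation. For $T\subseteq S$, setting $\xi_q=0$ for $q\notin T$ gives a surjection $A_S\to A_T$.

Put $\Lambda=\Fp[[\Gamma_S]]$, and let $\omega$ be its augmentation ideal. By Quillen's theorem \cite{Qu}, the algebra $\gr\Lambda=\bigoplus\omega^n/\omega^{n+1}$ is the restricted enveloping algebra of the Lie algebra of the Zassenhaus filtration of $\Gamma_S$. Proposition~\ref{pres} gives a surjection from $L_S$ onto this Lie algebra, and hence a surjection $A_S\to\gr\Lambda$. It sends $\xi_q$ to the class of $e_q=x_q-1$.

If $p=2$, we put $g=c-1\in\Lambda$ and $\gamma=\sum\varepsilon_q\xi_q$. If $p$ is odd, we put $g=0$ and $\gamma=0$.

We shall use the following consequences of the Poincar\'e-Birkhoff-Witt theorem. Let $L$ be a positively graded restricted Lie algebra with finite-dimensional components, and let $A=u(L)$.
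\begin{itemize}
\item[(P1)] If $0\neq\xi\in L_1$ and $\xi^p=0$, then $A$ is a free right $\Fp[\xi]/(\xi^p)$-module. Hence $H_{A\xi}=sH_A$.
\item[(P2)] If moreover $\zeta\in L\setminus\Fp\xi$ is homogeneous and $\zeta^p=0$, then $A$ and $A\xi$ are free left $\Fp[\zeta]/(\zeta^p)$-modules.
\item[(P3)] If $\alpha\in L_1$ is not nilpotent, then $A$ is free on either side over $\Fp[\alpha]$. Hence $\alpha$ is not a zero divisor.
\end{itemize}
For (P2), use an ordered basis of $L$ with $\zeta$ first and $\xi$ last.

\subsection{The inequality}
Let $P=\bigoplus_{q\in S}\Lambda e_q$ (an external direct sum).

\begin{Proposition}\label{ineq}
Assume that $S$ contains a core, that $|S|=d$, and that $H_{A_S}\leq1/\chi_d$. Then $A_S\to\gr\Lambda$ is an isomorphism and $H_{A_S}=1/\chi_d$. Moreover, there are exact sequences of modules
\begin{gather}
0\to\Lambda g\xrightarrow{\partial_3}P\xrightarrow{\partial_2}P\xrightarrow{\partial_1}\Lambda\to\Fp\to0,\label{eq:res}\\
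0\to A_S\gamma\to\bigoplus_{q\in S}A_S\xi_q\to\bigoplus_{q\in S}A_S\xi_q\to A_S\to\Fp\to0.\label{eq:grres}
\end{gather}
If $p=2$, then $\partial_3(v)=v\sigma$ for some $\sigma\in P$.
\end{Proposition}

\begin{proof}
Let $H$ be the Hilbert series of $\gr\Lambda$. Apply (P1) to $\gr\Lambda$ and lift a homogeneous basis to $\Lambda$. This shows that $\Lambda e_q\cap\omega^n=\omega^{n-1}e_q$, and that $\Lambda e_q$ with this filtration has Hilbert series $sH$. It also shows that the left annihilator of $e_q$ is $\Lambda e_q^{p-1}$. If $p=2$, the same holds for $g$, since $g^2=0$ and $\gamma\neq0$. Put $P_n=\bigoplus_q(\Lambda e_q\cap\omega^n)$.

\smallskip
{\bf Step 1:} \emph{The maps $\partial_1$ and $\partial_2$.} Let $\partial_1$ be the sum of the components. Then $\partial_1(P_n)=\omega^n$ for $n\geq1$.

Let $F$ be the free pro-$p$ group on the $x_q$, and put $f_q=y_q-1$. The augmentation ideal $\omega_F$ of $\Fp[[F]]$ is a free left module on the $e_q$. Hence there is a surjection
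$$D:\omega_F\to P,\qquad \sum u_qe_q\mapsto(u_qe_q)_q.$$
It satisfies $D(uv)=uD(v)$ for $v\in\omega_F$. The kernel of $\partial_1$ is the image under $D$ of the closed ideal generated by the elements $e_q^p$ and $e_qf_q-f_qe_q$. Since $D(e_q^p)=0$, this kernel is generated as a $\Lambda$-module by the elements
$$\rho_q=e_qD(f_q)-f_qD(e_q)\in P_2.$$
As $e_q$ and $f_q$ commute in $\Lambda$, we have $e_q^{p-1}\rho_q=0$. So there is a homomorphism $\partial_2:P\to P$ with $\partial_2(D(e_q))=\rho_q$. Its image is $\ker\partial_1$, and $\partial_2(P_n)\subseteq P_{n+1}$.

\smallskip
{\bf Step 2:} \emph{The map $\partial_3$.} This map is zero for odd $p$, so let $p=2$. Lift $g$ to $\tilde g\in\omega_F$. Then $gD(\tilde g)\in\ker\partial_1$, so $gD(\tilde g)=\partial_2\sigma$ for some $\sigma\in P$. Put $\partial_3(v)=v\sigma$ for $v\in\Lambda g$. Since $g^2=0$, we have $\partial_2\partial_3=0$.

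Write $\sigma\equiv\sum\lambda_qD(e_q)$ mod $P_2$, with $\lambda_q\in\mathbb F_2$. The elements $e_rD(e_q)$ with $r\neq q$ form a basis of $P_2/P_3$. Comparing coefficients in $gD(\tilde g)=\partial_2\sigma$, we get
$$\lambda_q\ell_{qr}+\lambda_r\ell_{rq}=\varepsilon_q\varepsilon_r\qquad(q\neq r).$$
The pair $(a_1,b_1)$ in the core gives $\lambda_{a_1}=1$. The pairs $(a_i,b_3)$ give $\lambda_{a_i}=\lambda_{b_3}$ for all $i$. Hence $\lambda_{a_2}=\lambda_{a_3}=1$.

T here are no arrows between $a_2$ and $a_3$, so $A_{\{a_2,a_3\}}$ is the free product of two copies of $\mathbb F_2[\xi]/(\xi^2)$. The element $\xi_{a_2}+\xi_{a_3}$ is not nilpotent there. By (P3), it is not a zero divisor in $A_S$. We conclude:

\smallskip
\noindent$(*)$ \emph{If $A_S\to\gr\Lambda$ is bijective in degrees less than $n$ and $v\in\Lambda\setminus\omega^{n-1}$, then $v\sigma\notin P_n$.}

\smallskip
\noindent Indeed, if $v$ has degree $k\leq n-2$ and leading form $\bar v$, then the components of $v\sigma$ at $a_2$ and $a_3$ add up to an element with leading form $\bar v(\xi_{a_2}+\xi_{a_3})\neq0$, of degree $k+1<n$.

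\smallskip
{\bf Step 3:} \emph{Counting dimensions.} For $n\geq1$ consider the complex
$$C_n:\quad 0\to\frac{\Lambda g}{\Lambda g\cap\omega^{n-1}}\to\frac P{P_n}\to\frac P{P_{n+1}}\to\frac\Lambda{\omega^{n+1}}\to\Fp\to0.$$
It is exact at the last three nonzero terms, by Step~1. Assume that $A_S\to\gr\Lambda$ is bijective in degrees less than $n$. By $(*)$, the only possible homology of $C_n$ is at $P/P_n$. Its dimension is therefore the Euler characteristic of $C_n$, which by \eqref{eq:chi} is the coefficient of $t^n$ in
\begin{equation}\label{eq:euler}
\frac{\chi_dH-1}{1-t}.
\end{equation}
In particular, this coefficient is non-negative.

We have $H\leq H_{A_S}\leq1/\chi_d$. Suppose that $H\neq1/\chi_d$, and let $n$ be the first degree in which they differ. Then the above assumption holds for $n$, while the coefficient of $t^n$ in \eqref{eq:euler} is negative. This is a contradiction.

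Thus $H=H_{A_S}=1/\chi_d$, and every $C_n$ is exact. The inverse limit of the $C_n$ is \eqref{eq:res}. The kernels of the surjections $C_n\to C_{n-1}$ are exact as well, and they are the homogeneous components of \eqref{eq:grres}.
\end{proof}

\begin{Corollary}\label{nonnil}
Let $S$ be as in Proposition~\ref{ineq}. Let $\alpha=\sum_{q\in S}\alpha_q\xi_q$, where $\alpha_q\neq0$ for at least two primes $q\equiv1\pmod{2p}$. Then $\alpha$ is not nilpotent in $A_S$.
\end{Corollary}

\begin{proof}
Otherwise, some $\zeta=\alpha^{p^k}\in L_S$ satisfies $\zeta\neq0$ and $\zeta^p=0$. This element is not a multiple of $\gamma$ or of any $\xi_q$. For $k>0$ this is clear by degree. For $k=0$ it follows from the hypothesis, since $\gamma$ involves no prime congruent to $1$ mod $2p$. By (P2), the sequence \eqref{eq:grres} is then a free resolution of $\Fp$ of finite length over $\Fp[\zeta]/(\zeta^p)$. No such resolution exists.
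\end{proof}

\section{The Hilbert series of $A_S$}

The goal of this section is the following result.

\begin{Theorem}\label{hilb}
If $S$ is well linked, then $H_{A_S}\leq1/\chi_{|S|}$. Hence all conclusions of Proposition~\ref{ineq} hold for $S$.
\end{Theorem}

\subsection{Degeneration}
Suppose that $S=I\sqcup J$. The \emph{pattern} of a monomial in the $\xi_q$ is obtained by replacing $\xi_q$ by the letter $\mathsf a$ if $q\in I$, and by the letter $\mathsf b$ if $q\in J$. Order the patterns of a given length lexicographically, with $\mathsf a>\mathsf b$. The \emph{top} of a nonzero homogeneous polynomial is the sum of its terms with the largest pattern.

For a connected graded algebra $B$, we denote by $B^+$ its augmentation ideal.

\begin{Lemma}\label{degen}
Let $B$ and $C$ be graded algebras generated by $\{\xi_q\}_{q\in I}$ and $\{\xi_q\}_{q\in J}$, respectively. Let $N\subseteq B^+\otimes C^+$ be a $(B,C)$-subbimodule. Assume that $B$ and $C$ are defined by, and $N$ is generated by, tops of relators of $A_S$. Then $H_{A_S}\leq H'$, where
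\begin{equation}\label{eq:degen}
\frac1{H'}=\frac1{H_B}+\frac1{H_C}-1+\frac{H_N}{H_BH_C}.
\end{equation}
\end{Lemma}

\begin{proof}
The top of a product is the product of the tops. So the tops of the elements of the defining ideal of $A_S$ span an ideal, and this ideal has the same Hilbert series. Hence $H_{A_S}\leq H'$, where $H'$ is the Hilbert series of the quotient of the free product $B*C$ by the ideal generated by $N$.

As a vector space,
$$B*C=\bigoplus_{k\geq0}C\otimes(B^+\otimes C^+)^{\otimes k}\otimes B.$$
Since $N$ is a subbimodule, the ideal it generates is spanned by the tensors in which one of the $k$ middle factors lies in $N$. Therefore
$$H'=\frac{H_BH_C}{1-(H_B-1)(H_C-1)+H_N},$$
which is \eqref{eq:degen}.
\end{proof}

\subsection{Cores}
\begin{Lemma}\label{core}
If $S=I\sqcup J$ is a core, then $H_{A_S}\leq1/\chi_{|S|}$.
\end{Lemma}

\begin{proof}
Let $B$ (resp.\ $C$) be the free product of the algebras $\Fp[\xi_q]/(\xi_q^p)$ with $q\in I$ (resp.\ $q\in J$). Then
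$$B^+=\bigoplus_{i\in I}B\xi_i,\qquad C^+=\bigoplus_{j\in J}\xi_jC,\qquad H_{B\xi_i}=sH_B,\qquad H_{\xi_jC}=sH_C.$$
Hence $1/H_B=1-|I|s$ and $1/H_C=1-|J|s$. The left annihilator of $\xi_i$ in $B$ is $B\xi_i^{p-1}\subseteq B\xi_i$. It follows that two distinct generators of $B$ have no common nonzero left annihilator. The symmetric statement holds for $C$.

Up to sign, the tops of the relators $[\xi_q,\eta_q]$ are
$$\xi_i\otimes\sum_{j\in J}\ell_{ij}\xi_j\quad(i\in I),\qquad\qquad\sum_{i\in I}\ell_{ji}\xi_i\otimes\xi_j\quad(j\in J).$$
Let $N$ be the bimodule they generate. On $B\otimes C$, let $\mathsf R_i$ be right multiplication by $\xi_i$ in the first factor, and let $\mathsf L_j$ be left multiplication by $\xi_j$ in the second. Then $N$ is the image of the map
\begin{gather*}
\Theta:\ \bigoplus_i\operatorname{Im}\mathsf R_i\ \oplus\ \bigoplus_j\operatorname{Im}\mathsf L_j\ \longrightarrow\ \bigoplus_{i,j}B\xi_i\otimes\xi_jC,\\
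\Theta\big((v_i),(u_j)\big)=\big(\ell_{ij}\mathsf L_jv_i+\ell_{ji}\mathsf R_iu_j\big)_{i,j}.
\end{gather*}
The map $\Theta$ has degree $1$, and its source has Hilbert series $|S|\,sH_BH_C$. By \eqref{eq:degen} and \eqref{eq:chi}, it is enough to show that $\ker\Theta=0$ if $p$ is odd, and that $\ker\Theta$ has Hilbert series $tsH_BH_C$ if $p=2$. Let $((v_i),(u_j))\in\ker\Theta$.

\smallskip
\emph{Odd $p$.} For each pair $(i,j)$, exactly one of $\ell_{ij}$ and $\ell_{ji}$ is nonzero, and each prime has two outgoing arrows. So each $v_i$ is killed by two of the $\mathsf L_j$, and each $u_j$ by two of the $\mathsf R_i$. Hence they all vanish.

\smallskip
\emph{The case $p=2$.} Write $i$ for $a_i$ and $j$ for $b_j$. The equations are
$$\mathsf L_1v_1=\mathsf L_2v_1=0,\qquad \mathsf L_jv_i=\mathsf R_iu_j\ \text{ for all other pairs }(i,j).$$
Thus $v_1=0$. Consider the injective maps
$$\varphi:B\to B^2,\ b\mapsto(b\xi_{a_2},b\xi_{a_3}),\qquad\quad \psi:C\to C^4,\ c'\mapsto(\xi_{b_j}c')_j.$$
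The array $(\mathsf L_jv_i)=(\mathsf R_iu_j)$, indexed by $i=2,3$ and all $j$, lies in
$$(B^2\otimes\psi(C))\cap(\varphi(B)\otimes C^4)=\varphi(B)\otimes\psi(C).$$
Hence there is a unique $x\in B\otimes C$ with $v_i=\mathsf R_ix$ for $i=2,3$ and $u_j=\mathsf L_jx$ for all $j$. The remaining equations say that $\mathsf L_3\mathsf R_1x=\mathsf L_4\mathsf R_1x=0$. Equivalently, $\mathsf R_1x=0$, that is, $x\in B\xi_{a_1}\otimes C$. Conversely, each such $x$ gives an element of $\ker\Theta$, of degree $\deg x+1$. So $\ker\Theta$ has Hilbert series $tsH_BH_C$.
\end{proof}

\subsection{Adjoining a prime}
\begin{proof}[Proof of Theorem~\ref{hilb}]
We use induction on $|S|$, starting from Lemma~\ref{core}. Let $S=T\sqcup\{j\}$, where $T$ is well linked and $j$ has arrows to two primes in $T$ that are $1$ mod $2p$. By induction, $H_{A_T}=1/\chi_{|T|}$. By Corollary~\ref{nonnil} and (P3), $\eta_j$ is not a zero divisor in $A_T$.

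Apply Lemma~\ref{degen} with $I=T$ and $J=\{j\}$. Each nonzero relator of $A_T$ is the top of the corresponding relator of $A_S$, and the top of $[\xi_j,\eta_j]$ is $-\eta_j\xi_j$. So we may take
$$B=A_T,\qquad C=\Fp[\xi_j]/(\xi_j^p),\qquad N=B\eta_j\otimes C^+.$$
Then $1/H_C=1-s$ and $H_N=tsH_BH_C$. Hence $1/H'=\chi_{|T|}-s+ts=\chi_{|S|}$.
\end{proof}

\section{Cohomology and growth of class groups}

In this section we prove Theorem~\ref{crit}. Let $K\in\mathcal F$ be ramified exactly at the well linked set $S$. Put $d=|S|$ and $\Gamma=\Gamma_S$. Assertion (d) is contained in Theorem~\ref{hilb}.

\subsection{Proof of (a) and (c)}
Let $U$ be an open subgroup of $G_K$ with fixed field $E$, and let $n=[E:\Q]=[\Gamma:U]$. The group $U$ contains no conjugate of any $x_q$. If $p=2$, it contains no conjugate of $c$, since $K$ is imaginary. Hence $U$ acts freely on $\Gamma/\langle x_q\rangle$, and on $\Gamma/\langle c\rangle$ if $p=2$.

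The module $\Lambda e_q$ has a filtration with $p-1$ quotients isomorphic to $\Fp[[\Gamma/\langle x_q\rangle]]$. So it is free of rank $n(p-1)/p$ over $\Fp[[U]]$. Similarly, for $p=2$ the module $\Lambda g$ is free of rank $n/2$. Thus \eqref{eq:res} is a free resolution of $\Fp$ over $\Fp[[U]]$.

If $p$ is odd, the resolution has length $2$, and $1-d(U)+r(U)=n$. The field $E$ is totally real, so $n-1=\dim\mathcal O_E^\times/(\mathcal O_E^\times)^p$. This proves (c). As $r(U)>0$, the cohomological dimension is exactly $2$.

If $p=2$, the resolution has length $3$, and
$$1-d(U)+r(U)-\dim H_3(U,\mathbb F_2)=n/2.$$
Let $W=\mathbb F_2[U\backslash\Gamma]$, a right $\Lambda$-module. The quotients $\Lambda/\Lambda e_q$ and $\Lambda/\Lambda g$ are free over $\mathbb F_2[[U]]$. Hence $H_3(U,\mathbb F_2)$ is the kernel of the map $Wg\to\bigoplus_qWe_q$, $w\mapsto w\sigma$. The sum of all cosets lies in $Wg$, because $c$ acts freely on $U\backslash\Gamma$. It is killed by $\omega$, so it lies in this kernel. Thus $H_3(U,\mathbb F_2)\neq0$, and the cohomological dimension is $3$. Moreover,
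$$r(U)-d(U)\geq n/2=\dim\mathcal O_E^\times/(\mathcal O_E^\times)^2,$$
as $E$ is totally imaginary. The reverse inequality is Shafarevich's theorem \cite{Sh}. This proves (a) and (c).

\subsection{Modules with small first cohomology}
For a nonzero finite-dimensional $A_S$-module $M$, put
$$h_S(M)=\frac{\dim\Ext^1_{A_S}(\Fp,M)}{\dim M}.$$
By the presentation of $A_S$, the group $\Ext^1_{A_S}(\Fp,M)$ is the space of \emph{cocycles} $(m_q)\in M^S$ modulo the \emph{coboundaries} $(\xi_qm)$, $m\in M$. Here the cocycles are the solutions of
\begin{align}
\xi_q^{p-1}m_q&=0&&(q\in S),\label{eq:c1}\\
\xi_q\sum_{r\in S}\ell_{qr}m_r&=\eta_qm_q&&(q\in S).\label{eq:c2}
\end{align}
Let $L_{S,\geq n}$ be the part of $L_S$ of degree at least $n$, and let $R_n(S)=u(L_S/L_{S,\geq n})$.

\begin{Lemma}\label{mono}
If $M$ is killed by $L_{S,\geq n}$, then $h_S(R_n(S))\leq h_S(M)$.
\end{Lemma}

\begin{proof}
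Since $R_n(S)$ is a Hopf algebra, $M\otimes R_n(S)$ is a free $R_n(S)$-module. So $h_S(R_n(S))=h_S(M\otimes R_n(S))$. All composition factors of $R_n(S)$ are trivial, so $M\otimes R_n(S)$ has a filtration with quotients isomorphic to $M$. Now use the subadditivity of $\dim\Ext^1$.
\end{proof}

\begin{Lemma}\label{four}
Let $S=I\sqcup J$ be a core. There is a $4$-dimensional $A_S$-module $V$ on which every $\eta_q$ is invertible, and for which every solution of \eqref{eq:c2} is a coboundary.
\end{Lemma}

\begin{proof}
Put $J'=J$ if $p$ is odd, and $J'=\{b_3,b_4\}$ if $p=2$. Let $X=\Fp^2$. Choose pairwise independent vectors $v_i\in X$ $(i\in I)$, and pairwise independent vectors $w_j\in X$ $(j\in J')$. This is possible because $|I|,|J'|\leq p+1$. Let $\mu_i$ and $\nu_j$ be nonzero linear forms vanishing on $v_i$ and $w_j$, respectively.

Let $V=X\otimes X$, and define
$$\xi_i(x\otimes y)=\mu_i(x)\,v_i\otimes y,\qquad\xi_j(x\otimes y)=x\otimes\nu_j(y)\,w_j$$
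for $i\in I$ and $j\in J'$. Let $\xi_j$ act as zero for $j\in J\setminus J'$. All these operators have square zero. For $q\in I\cup J'$, the elements $\xi_q$ and $\eta_q$ act on different tensor factors. Hence $V$ is an $A_S$-module.

On one of the tensor factors, each $\eta_q$ acts as a combination, with nonzero coefficients, of two nilpotent operators of rank one with distinct images. Such a combination is invertible. The only exceptions are $\eta_{b_3}$ and $\eta_{b_4}$ for $p=2$. They act as the sum of the three nonzero nilpotent matrices in $M_2(\mathbb F_2)$, which is the identity.

Let $(m_q)$ satisfy \eqref{eq:c2}. Since $\eta_q$ is invertible and commutes with $\xi_q$, we have $m_q\in\xi_qV$. So
$$m_i=v_i\otimes u_i\ \ (i\in I),\qquad m_j=u_j\otimes w_j\ \ (j\in J'),\qquad m_j=0\ \ (j\in J\setminus J'),$$
with $u_i,u_j\in X$. Equation \eqref{eq:c2} for $q=i\in I$ becomes
$$\sum_{j\in J'}\ell_{ij}\big(\mu_i(u_j)-\nu_j(u_i)\big)\,w_j=0.$$
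Exactly two of the $\ell_{ij}$ with $j\in J'$ are nonzero. Therefore
\begin{equation}\label{eq:agree}
\mu_i(u_j)=\nu_j(u_i)
\end{equation}
whenever $i\to j$ and $j\in J'$. If $p=2$, this covers all of $I\times J'$. If $p$ is odd, the equations for $q\in J$ give \eqref{eq:agree} in the same way whenever $j\to i$. So \eqref{eq:agree} holds on $I\times J'$ in both cases.

The forms $\mu_{a_1},\mu_{a_2}$ are a basis of $X^*$. After subtracting a coboundary we may therefore assume that $u_{a_1}=u_{a_2}=0$. Then \eqref{eq:agree} gives $u_j=0$ for all $j\in J'$, and next $u_i=0$ for all $i\in I$.
\end{proof}

\begin{Proposition}\label{small}
If $S$ is well linked, then $h_S(R_n(S))\leq|S|/n$ for all $n\geq1$.
\end{Proposition}

\begin{proof}
First let $S$ be a core. Let $M=V\otimes\Fp[\tau]/(\tau^n)$, where $\xi_q$ acts as $\xi_q\otimes\tau$. This module is killed by $L_{S,\geq n}$. If $(m_q)$ is a cocycle, then for each $k\leq n-2$ the coefficients of $\tau^k$ in the $m_q$ form a solution of \eqref{eq:c2} in $V$. By Lemma~\ref{four}, the space of cocycles has dimension at most $4(n-1)+4|S|$. Since $V$ has no nonzero vector killed by all $\xi_q$, the space of coboundaries has dimension $4(n-1)$. So $h_S(M)\leq|S|/n$, and Lemma~\ref{mono} applies.

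Now let $S=T\sqcup\{j\}$ as in the proof of Theorem~\ref{hilb}. Regard $M=R_n(T)$ as an $A_S$-module on which $\xi_j$ acts as zero. For a cocycle $(m_q)$, equation \eqref{eq:c2} with $q=j$ says that $\eta_jm_j=0$. The cocycles with $m_j=0$ are cocycles for $A_T$, and the coboundaries for $A_S$ and $A_T$ agree. Hence
$$h_S(M)\leq h_T(M)+\frac{\dim\ker(\eta_j|_M)}{\dim M}.$$
By Corollary~\ref{nonnil}, $\eta_j$ is not nilpotent in $L_T$. So $M$ is free over $\Fp[\eta_j]/(\eta_j^{p^k})$, where $p^k$ is the least power of $p$ with $p^k\geq n$. Thus the last term is at most $1/n$. The result follows by induction and Lemma~\ref{mono}.
\end{proof}

\subsection{Proof of (b)}
Let $\{\Gamma_n\}$ be the Zassenhaus filtration of $\Gamma$. By Theorem~\ref{hilb}, its Lie algebra is $L_S$. Hence $[\Gamma:\Gamma_n]=\dim R_n(S)$, and lifts of homogeneous generators of the restricted Lie algebra $L_{S,\geq n}$ generate $\Gamma_n$. The minimal number of such generators is $\dim\Ext^1_{u(L_{S,\geq n})}(\Fp,\Fp)$. By Shapiro's lemma, this equals $\dim\Ext^1_{A_S}(\Fp,R_n(S)^*)$. Finite-dimensional Hopf algebras are Frobenius, so $R_n(S)^*\cong R_n(S)$. Proposition~\ref{small} now gives
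\begin{equation}\label{eq:zass}
d(\Gamma_n)\leq\frac dn\,[\Gamma:\Gamma_n].
\end{equation}

The group $U=\Gal(K_\infty/K_m)$ is the $m$-th derived subgroup of $G_K$, so it is contained in $\Gamma_n$ for $n=2^m$. By the Schreier formula and \eqref{eq:zass},
$$\rk_p\Cl(K_m)-1=d(U)-1\leq[\Gamma_n:U]\,d(\Gamma_n)\leq\frac d{2^m}\,[K_m:\Q].$$
By (a), $G_K$ is infinite, so $[K_m:\Q]\to\infty$ and the rank gradient is zero. This completes the proof of Theorem~\ref{crit}. \qed

\appendix
\section{Almost all cyclic fields are well linked}

We prove Theorem~\ref{dens}. All implied constants depend only on $p$.

\subsection{Counting fields}
Let $w$ be the multiplicative function supported on squarefree integers with $w(q)=p-1$ for primes $q\equiv1\pmod p$, and $w(q)=0$ for other primes. For $w(f)\neq0$, let $S(f)$ be the set of prime factors of $f$.

There are $O(w(f))$ fields in $\mathcal F$ whose set of ramified primes is $S(f)$ or $S(f)\cup\{p\}$, and their conductors are at least $f$. The number of fields in $\mathcal F$ of conductor at most $X$ is $\gg X$ (see, e.g., \cite{Wr}). Ordering by conductor is the same as ordering by discriminant. For a set $\mathcal E$ of positive integers, put
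$$\delta(\mathcal E)=\limsup_{X\to\infty}\frac1X\sum_{f\leq X,\ f\in\mathcal E}w(f).$$
It suffices to show that $S(f)$ and $S(f)\cup\{p\}$ are both well linked for $f$ outside a set with $\delta=0$.

By Mertens' theorem for progressions, $\prod_{q\leq x}(1+w(q)/q)\asymp\log x$. The standard bound for sums of non-negative multiplicative functions \cite[Theorem~III.3.5]{Te} therefore gives
\begin{equation}\label{eq:sieve}
\sum_{f\leq x}v(f)\ll x\prod_{q\leq x}\frac{1+v(q)/q}{1+w(q)/q}\qquad(x\geq2)
\end{equation}
for every multiplicative $v$ with $0\leq v\leq w$.

\subsection{Small primes}
\begin{Lemma}\label{head}
Let $y\geq p$ and $\epsilon>0$. For $f$ outside a set with $\delta<\epsilon$, there is a well linked set $T'\subseteq S(f)$ with the following properties. It contains all prime factors of $f$ up to $y$, and $p$ has arrows to two primes in $T'$ that are $1$ mod $2p$.
\end{Lemma}

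\begin{proof}
Let $Q\subset\calP\setminus\{p\}$ be a set of primes of positive density. By \eqref{eq:sieve}, we can choose a finite subset $Q'\subset Q$ such that the integers with no prime factor in $Q'$ form a set with $\delta$ as small as we like. We call this \emph{selecting} a prime factor from $Q$. It has only finitely many possible outcomes, so we can iterate it finitely many times, letting each $Q$ depend on the earlier outcomes.

Let $T\subset\calP$ be finite. Suppose first that $p$ is odd. For a new prime $q\equiv1\pmod p$ and $r\in T$, the arrows $q\to r$ and $r\to q$ are determined by the splitting of $q$ in $k_r(\zeta_p)$ and in $\Q(\zeta_p,r^{1/p})$, respectively. These $2|T|$ fields are linearly disjoint over $\Q(\zeta_p)$. Indeed, this is clear within each of the two families, and $\Gal(\Q(\zeta_p)/\Q)$ acts on their Galois groups by different characters. By Chebotarev's theorem, any prescription of arrows between $q$ and $T$ holds for a set of primes of positive density.

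If $p=2$, we can likewise prescribe $q$ mod $4$, the arrows $q\to r$ for odd $r\in T$, and the arrow $2\to q$. The arrows $r\to q$ for odd $r$ are then given by quadratic reciprocity. The definition of a core is consistent with reciprocity.

We can thus select, one prime at a time, a core $T\subseteq S(f)$. Next, for each $j\in\calP\setminus T$ with $j\leq y$, we select two distinct prime factors $q\equiv1\pmod{2p}$ of $f$ such that $j\to q$ and $q\to r$ for all $r\in T$. Let $T'$ consist of $T$, followed by all these primes $q$, followed by the remaining prime factors of $f$ up to $y$.
\end{proof}

\subsection{Large primes}
Call a prime factor $j$ of $f$ \emph{poor} if it has arrows to at most one smaller prime factor of $f$ that is $1$ mod $2p$. Let $\mathcal E_y$ be the set of $f$ with a poor prime factor $j>y$.

\begin{Lemma}\label{tail}
We have $\delta(\mathcal E_y)\to0$ as $y\to\infty$.
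\end{Lemma}

\begin{proof}
For a large integer $k$, let $\Sigma_k$ be the sum of $w(f)$ over those $f\leq X$ which have a poor prime factor $j$ with $e^k<\log j\leq e^{k+1}$. It is enough to bound $\Sigma_k/X$, uniformly in $X$, by the terms of a convergent series. We may assume that $X>\exp(e^k)$.

Put $z=\exp(e^{k/2})$ and $h=\lfloor k/10\rfloor$. Let $\nu(f)$ be the number of prime factors of $f$ that are at most $z$ and congruent to $1$ mod $2p$. The sum of $w(q)/q$ over all such primes $q\leq z$ is at least $\frac12\log\log z-O(1)$. Applying \eqref{eq:sieve} to $2^{-\nu}w$, we see that the $f$ with $\nu(f)<h$ contribute
$$\ll2^hX(\log z)^{-1/4}\leq 2^{k/10}e^{-k/8}X.$$

Now let $\nu(f)\geq h$. Write $f=f_0\,j\,f_1$, where $f_0$ is the product of the prime factors up to $z$. Fix $f_0$, and let $m$ be the product of $h$ of the primes counted by $\nu(f_0)$. Then $m^2\leq\exp(e^k)$ for large $k$.

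A poor $j$ is a $p$-th power modulo all but at most one prime factor of $m$. So it lies in a fixed set of invertible residue classes mod $m$, of proportion $\kappa=(1+h(p-1))p^{-h}$. Let $\mathcal J$ be the set of primes in these classes with $e^k<\log j\leq e^{k+1}$. The Brun-Titchmarsh inequality and partial summation give
$$\sum_{j\in\mathcal J}\frac1j\ll\kappa,\qquad\quad|\mathcal J\cap[1,x]|\ll\frac{\kappa x}{\log z}\quad\text{for all }x>0.$$
By \eqref{eq:sieve}, the sum of $w(f_1)$ over those $f_1\leq x$ with no prime factor up to $z$ is $\ll1+x/\log z$. Hence the given $f_0$ contributes
$$\ll w(f_0)\sum_{j\in\mathcal J,\ j\leq X/f_0}\Big(1+\frac X{f_0j\log z}\Big)\ll\frac{w(f_0)}{f_0}\cdot\frac{\kappa X}{\log z}.$$
Finally, $\sum_{f_0}w(f_0)/f_0\ll\log z$. Altogether,
$$\Sigma_k/X\ll2^{k/10}e^{-k/8}+k\,p^{-k/10},$$
and this is summable in $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dens}]
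Given $\epsilon>0$, choose $y\geq p$ with $\delta(\mathcal E_y)<\epsilon$. Let $f\notin\mathcal E_y$ satisfy the conclusion of Lemma~\ref{head}. Start with $T'$ and adjoin the remaining prime factors of $f$ in increasing order. None of them is poor, so $S(f)$ is well linked. By the last property of $T'$, so is $S(f)\cup\{p\}$. The excluded integers form a set with $\delta<2\epsilon$, and $\epsilon$ is arbitrary.
\end{proof}

\end{document}
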